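\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[On the growth of the BMN index]{On the growth of the BMN index and the homology of three commuting matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05A16, 11P55, 16E45, 60B20, 81T60}

\begin{abstract}
We prove that the BMN sector of $\mathcal N=4$ super Yang--Mills theory has entropy of order $N^2$ at charges of order $N^2$, as predicted by Choi, Kim, Lee, Lee, and Park and by Chang. The states being counted form the invariant homology of the derived scheme of three commuting $N\times N$ matrices. The result comes from a uniform asymptotic formula for a specialization of their index.
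\end{abstract}

\maketitle

\section{Introduction and statement of results}

The matrix model of Berenstein, Maldacena, and Nastase (BMN) \cite{BMN} was proposed as a description of M-theory on a plane wave. It also arises as a truncation of $\mathcal N=4$ super Yang--Mills theory. A basic question is whether it has enough supersymmetric (BPS) states to form a black hole. For $N\times N$ matrices this requires an entropy of order $N^2$.

The states in question have a purely algebraic description. Let $\mathcal A_N$ be the free graded commutative $\C$-algebra on the entries of seven $N\times N$ matrices: $X_1,X_2,X_3$ in homological degree $0$, $\Psi_1,\Psi_2,\Psi_3$ in degree $1$, and $\Xi$ in degree $2$. It carries the differential
\[
d\Psi_1=[X_2,X_3],\quad d\Psi_2=[X_3,X_1],\quad d\Psi_3=[X_1,X_2],\quad d\Xi=\sum_{a=1}^3[X_a,\Psi_a].
\]
The homology $\mathcal H_N$ of the $\mathrm{GL}_N$-invariants of $\mathcal A_N$ is the space of one-loop BPS operators in the \emph{BMN sector} \cite{CKLLP}. In algebra it is known as the invariant \emph{representation homology} of the polynomial ring in three variables \cite{BKR}.

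Give $X_a$ the multidegree $e_a\in\Z^3$, give $\Psi_a$ the multidegree $(1,1,1)-e_a$, and give $\Xi$ the multidegree $(1,1,1)$. For $\bn=(n_1,n_2,n_3)$, let $h_N(\bn)$ be the dimension of $\mathcal H_N$ in multidegree $\bn$, and let $d_N(\bn)$ be the corresponding Euler characteristic. By the Molien--Weyl formula, the \emph{BMN index} $\mathcal I_N:=\sum_{\bn}d_N(\bn)x_1^{n_1}x_2^{n_2}x_3^{n_3}$ equals
\begin{equation}\label{index}
\int_{U(N)}\exp\Bigg(\sum_{j\geq1}\frac{1-(1-x_1^j)(1-x_2^j)(1-x_3^j)}{j}\left|\tr U^j\right|^2\Bigg)dU.
\end{equation}

Choi, Kim, Lee, Lee, and Park \cite{CKLLP} predicted that this sector has the entropy of a black hole for large $N$. They found a formal saddle point of \eqref{index} with entropy
\begin{equation}\label{smallBH}
\frac{2\pi}{N}\sqrt{\frac{2n_1n_2n_3}{3}}
\end{equation}
when the ratios $n_a/N^2$ are small. Chang \cite{Ch} identified \eqref{index} with the index of the trivial vacuum of the matrix model, and asked whether the entropy is of order $N^2$ for arbitrary values of these ratios. We state the prediction as follows.

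\begin{conjecture}[Choi--Kim--Lee--Lee--Park, Chang]\label{conj}
Fix $\epsilon_1,\epsilon_2,\epsilon_3>0$ and let $n_a=\lfloor\epsilon_aN^2\rfloor$. Then $\log h_N(\bn)\asymp N^2$ as $N\to\infty$.
\end{conjecture}

The evidence so far consists of formal saddle points and of computations for small $N$ \cite{Ch,CDL}. One difficulty is that the saddle behind \eqref{smallBH} is subdominant in the integral for real fugacities \cite{Ch}. Another is that the model has no Cardy limit \cite{Le}, which is the usual source of black hole growth. Moreover, Komatsu, Lee, and Patel \cite{KLP} found that the index summed over all vacua has entropy only $O(N)$, so cancellation is a real concern. Here we show that it does not destroy the growth of \eqref{index}. Set
\[
D_N(n):=\max\left\{|d_N(\bn)| : n_1+n_2+n_3\leq n\right\}.
\]

\begin{theorem}\label{main}
Conjecture \ref{conj} holds, and the growth is visible in the index. Namely, there is an absolute constant $c>0$ such that, for all sufficiently large $N$ and all $n$ with $N\log N\leq n\leq N^2$,
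\begin{equation}\label{mainbound}
\log D_N(n)\geq c\,n^{\frac43}N^{-\frac23}.
\end{equation}
In particular, $\log D_N(\epsilon N^2)\asymp N^2$ for every fixed $\epsilon>0$.
\end{theorem}

\begin{remarks*}\mbox{ }
\begin{enumerate}
\item[1.] The entropy \eqref{smallBH} is $O(n^{3/2}/N)$, which is smaller than \eqref{mainbound} when $n/N^2$ is small. Hence \eqref{smallBH} does not describe the largest coefficients of $\mathcal I_N$.
\item[2.] The theorem concerns the index in three variables. We make no claim about its restriction to $x_1=x_2=x_3$, where further cancellation may occur, and we do not determine the best value of $c$.
\item[3.] The $SU(N)$ index is $\mathcal I_N/\mathcal I_1$, and the coefficients of $\mathcal I_1$ grow at most polynomially. So \eqref{mainbound} also holds for $SU(N)$.
\end{enumerate}
\end{remarks*}

The simplest elements of $\mathcal H_N$ are the \emph{gravitons}. They form the subalgebra generated by the image of the trace map from the reduced cyclic homology of the polynomial ring \cite{BKR}. Classes outside this subalgebra are called \emph{fortuitous}. Such classes were constructed for $N=2$ in \cite{CKLLP} and for all $N$ in \cite{dMKL}. See also \cite{BFPRW} for the failure of the derived Harish-Chandra isomorphism in three variables. Theorem \ref{main} shows that almost all classes are fortuitous.

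\begin{corollary}\label{fortuitous}
There are absolute constants $C,c'>0$ such that, for large $N$ and $CN^{8/7}\leq n\leq N^2$, gravitons account for a proportion at most $\exp(-c'n^{4/3}N^{-2/3})$ of the dimension of $\mathcal H_N$ in total degree $n$.
\end{corollary}

We deduce Theorem \ref{main} from a sharp result in one variable. For $|\alpha|=1$ and $L\in\N$, define $\tau_N(E)$ by
\begin{equation}\label{taudef}
\sum_{E\geq0}\tau_N(E)q^E:=\frac{\mathcal I_N}{\mathcal I_\infty}\left(\alpha q,q^L,q^{L+1}\right),\qquad \mathcal I_\infty:=\prod_{a=1}^3\prod_{j\geq1}\frac1{1-x_a^j}.
\end{equation}

\begin{theorem}\label{twisted}
Let $\alpha=e^{-i\theta}$, where $\theta/\pi<1$ is a quadratic irrational sufficiently close to $1$. Let $L$ be even and sufficiently large in terms of $\alpha$. If $N\geq2$, $E\geq N\log N$, and $E/N^2\to0$, then
\[
\log\max_{E'\leq E}|\tau_N(E')|\sim\frac{3\re\left(A^{1/3}\right)}{4\left(L(L+1)\right)^{1/3}}\,E^{\frac43}N^{-\frac23},
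\]
where $A:=\mathrm{Li}_3(\alpha^{-1})-\zeta(3)$ and the cube root is the principal one.
\end{theorem}

\begin{remarks*}\mbox{ }
\begin{enumerate}
\item[1.] The main term comes from a stack of about $E/(2N)$ ``giant gravitons'', in the language of Imamura \cite{Im} and Gaiotto--Lee \cite{GL} (see \cite{Hu} for a proof of the expansion in \cite{GL}). The idea of obtaining black hole entropy by maximizing over the size of such a stack appears heuristically in \cite{CKLL,BC}. The expansion we use is that of Murthy \cite{Mu}.
\item[2.] The stack is described by a matrix integral with complex weight, which we need with relative error $o(1)$ uniformly in its dimension. We evaluate it by a complex form of the change of variables of Shcherbina \cite{Sh} and Bekerman--Figalli--Guionnet \cite{BFG}. For matrix integrals with complex potentials, see also \cite{GKL}.
\end{enumerate}
\end{remarks*}

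Section 2 contains Murthy's expansion, the choice of $\alpha$ and $L$, and an estimate for Gaussian matrices. In Section 3 we split the terms of the expansion into residues and study these near the unit circle. In Section 4 we extract coefficients and prove the results above.

\section{Preliminaries}

\subsection{Murthy's expansion}
From now on $x_1=x:=\alpha q$, $x_2=q^L$, and $x_3=q^{L+1}$. For $j\in\Z$ put $P_j:=\sum_{a=1}^m(z_a^j-w_a^j)$. Murthy \cite{Mu} derived the following identity from the Borodin--Okounkov formula \cite{BO}. We quote it in the form \cite[(2.1)]{En}.

\begin{lemma}\label{Murthy}
As formal power series in $f_1,f_2,\dots$,
\[
\prod_{j\geq1}(1-f_j)\int_{U(N)}\exp\Bigg(\sum_{j\geq1}\frac{f_j}j\left|\tr U^j\right|^2\Bigg)dU=\sum_{m\geq0}G_m.
\]
Here $G_m$ is the constant term in $z_1,\dots,z_m,w_1,\dots,w_m$ of
\[
\frac{(-1)^m}{m!^2}\prod_{a=1}^m\left(\frac{w_a}{z_a}\right)^{N+1}\det\left(\frac1{1-w_a/z_b}\right)^2\exp\Bigg(-\sum_{j\geq1}\frac{f_jP_jP_{-j}}{j(1-f_j)}\Bigg),
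\]
with the determinant expanded in powers of $w_a/z_b$.
\end{lemma}

We take $f_j=1-\prod_a(1-x_a^j)$, so that $\sum_mG_m$ is the series \eqref{taudef}. In the exponential, the coefficient of $q^E$ has total degree at least $-E$ in the $w_a$. Therefore
\begin{equation}\label{valuation}
G_m\in q^{mN}\C[[q]].
\end{equation}

Write $(u;x)_\infty:=\prod_{n\geq0}(1-ux^n)$ and
\[
\Phi(u):=(u;x)_\infty\left(u^{-1};x\right)_\infty,\qquad \omega_j:=\frac1{1-x^j}\left(\frac1{(1-x_2^j)(1-x_3^j)}-1\right).
\]
The zeros of $\Phi$ are the points of $x^\Z$. They are simple, except for a double zero at $1$. Since $f_j/(1-f_j)=x^j/(1-x^j)+\omega_j$, Cauchy's determinant formula gives, for $0<|q|<1$,
\begin{equation}\label{Gm}
G_m(q)=\frac1{m!^2}\oint J\exp\Bigg(-\sum_{j\geq1}\frac{\omega_j}jP_jP_{-j}\Bigg)\prod_{a=1}^m\left(\frac{w_a}{z_a}\right)^N\frac{dz_a}{2\pi iz_a}\frac{dw_a}{2\pi iw_a}.
\end{equation}
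The contours are $|z_a|=1$ and $|w_a|=|q|^{1/2}$, and
\begin{equation}\label{J}
J:=\prod_a\frac{(x;x)_\infty^2}{\Phi(w_a/z_a)}\prod_{a<b}\frac{\Phi(z_a/z_b)\Phi(w_a/w_b)}{\Phi(w_a/z_b)\Phi(w_b/z_a)}.
\end{equation}

\subsection{The choice of $\alpha$ and $L$}
Define
\[
\psi(v):=\sum_{j\geq1}\frac{(\alpha^{-j}-1)\cos jv}{j^3},
\]
so that $A=\psi(0)$. As $\theta$ increases to $\pi$, we have $A\to-\frac74\zeta(3)$, while $\im A=\theta(\pi-\theta)(2\pi-\theta)/12>0$. Thus $\phi_0:=\frac13\arg A$ is slightly smaller than $\frac\pi3$. Put
\[
\xi_0:=\tan\phi_0,\qquad\Theta_0:=|A|\cos^3\phi_0,\qquad I:=\left\{\xi\in\R:\big||\xi|-\sqrt3\big|\leq\tfrac1{10}\right\}.
\]

\begin{lemma}\label{psiLemma}
There is a constant $c_0\in(0,\frac1{20})$ such that the following hold when $\theta<\pi$ is close enough to $\pi$.
\begin{enumerate}
\item If $\xi\in I$ and $0<|v|\leq\pi$, then
\[
\re\frac{A-\psi(v)}{(1+i\xi)^2}\gg v^2\log\frac{2\pi}{|v|}.
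\]
\item If $\xi_j\in\R$ and $0\leq t_j\leq1$ for all $j$, and $\xi_1\notin I$, then
\[
\re\sum_{j\geq1}\frac{(\alpha^{-j}-1)t_j}{j^3(1+i\xi_j)^2}\leq\Theta_0-c_0.
\]
\item On $\R$, the function $\re(A(1+i\xi)^{-2})$ has maximum $\Theta_0$, attained only at $\xi_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $-\re(1+i\xi)^{-2}=(\xi^2-1)/(1+\xi^2)^2$ exceeds $\frac1{10}$ on $I$ and tends to $0$ at infinity. Its maximum is $\frac18$, attained only at $\pm\sqrt3$. For $\alpha=-1$ we have
\[
A-\psi(v)=-2\sum_{j\text{ odd}}\frac{1-\cos jv}{j^3},\qquad\Theta_0=\frac14\sum_{j\text{ odd}}\frac1{j^3}.
\]
This proves (1) and (2) in that case.

Now let $\varepsilon=|\alpha+1|$. Since $|\alpha^{-j}-(-1)^j|\leq j\varepsilon$, passing from $-1$ to $\alpha$ changes both sides of (2) by $O(\varepsilon)$. It changes $A-\psi(v)$ by $O(\varepsilon v^2)$. For $|v|\geq1$ this follows from the same bound. For $|v|\leq1$ it holds because $\sum_j\alpha^{-j}j^{-3}(1-\cos jv)$ is analytic in $(\theta,v)$ and vanishes to second order at $v=0$. So (1) and (2) persist for small $\varepsilon$.

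With $\xi=\tan\phi$, the function in (3) is $|A|\cos^2\phi\cos(3\phi_0-2\phi)$. Its derivative is $2|A|\cos\phi\sin(3\phi_0-3\phi)$. Its local maxima are $|A|\cos^3\phi_0$ and $|A|\cos^3(\phi_0-\frac{2\pi}3)$, and the first is larger because $\phi_0<\frac\pi3$.
\end{proof}

Define $\Theta(\xi):=\re(A(1+i\xi)^{-2})$ for $\xi\in I$, and $\Theta(\xi):=\Theta_0-c_0$ otherwise. We fix $\theta$ so close to $\pi$ that, in addition, $\theta>3$, $|\xi_0-\sqrt3|\leq\frac1{20}$, and $\Theta\geq\frac15$. Then $\Theta\leq\Theta_0$, and
\begin{equation}\label{gap}
\sup_{|\xi-\xi_0|\geq\eta}\Theta(\xi)<\Theta_0\qquad\text{for every }\eta>0.
\end{equation}
As $\theta/\pi$ is a quadratic irrational, $|1-\alpha^j|\gg1/j$. Hence
\[
C_\alpha:=\sum_{j\geq1}\frac1{j^3|1-\alpha^j|}<\infty.
\]
We fix an integer $R\geq100C_\alpha$ and set $L:=2R+2$ and $\lambda:=L(L+1)$. Implied constants may depend on $\alpha$ and $R$.

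\subsection{Gaussian matrices}
The Gaussian unitary ensemble (GUE) of size $n$ has eigenvalue density $\varrho_n/g_n$, where
\[
\varrho_n(y):=e^{-\frac n2\sum_ay_a^2}\prod_{a<b}(y_a-y_b)^2,\qquad g_n:=(2\pi)^{\frac n2}n^{-\frac{n^2}2}\prod_{j=1}^nj!.
\]
We put $g_0:=1$. Stirling's formula gives
\begin{equation}\label{gratio}
\log\frac{g_{n+1}}{g_n}=\log(n+1)-\frac{3n}2+O(1).
\end{equation}
Let $\sigma$ be the semicircle law on $[-2,2]$. We need three known facts about the GUE.
\begin{enumerate}
\item[(G1)] The probability that $\max_a|y_a|>3$ tends to $0$ as $n\to\infty$ \cite{AGZ}.
\item[(G2)] If $f$ is $1$-Lipschitz, then $\sum_af(y_a)$ deviates from its mean by more than $t$ with probability at most $2e^{-ct^2}$, where $c>0$ is absolute \cite[Section 2.3]{AGZ}.
\item[(G3)] The distribution function of the mean empirical measure is uniformly within $O(1/n)$ of that of $\sigma$ \cite{GT}.
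\end{enumerate}

\begin{lemma}\label{GUE}
Let $\rho\geq3$. Suppose that $K(y,y')$ is symmetric and holomorphic for $|y|,|y'|\leq\frac32\rho$, that $|K|\leq\varepsilon$ there, and that $\int K(y,y')\,d\sigma(y')=0$ for all $y$. If $\varepsilon$ is sufficiently small, then uniformly in $n$
\[
\int_{[-\rho,\rho]^n}\Big|e^{\sum_{a,b}K(y_a,y_b)}-1\Big|\varrho_n(y)\,dy\ll\varepsilon g_n.
\]
\end{lemma}

\begin{proof}
Let $e_p(y)=(y/\rho)^p$ on $[-\rho,\rho]$, extended continuously by constants. Put $\mathcal L_p:=\sum_ae_p(y_a)-n\int e_p\,d\sigma$. Expanding $K$ in a power series and centering in each variable gives, on $[-\rho,\rho]^n$,
\[
\sum_{a,b}K(y_a,y_b)=\sum_{p,p'\geq1}k_{p,p'}\mathcal L_p\mathcal L_{p'},\qquad|k_{p,p'}|\leq\varepsilon\left(\tfrac23\right)^{p+p'}.
\]
This has modulus at most $\varepsilon\mathcal L^2$, where $\mathcal L:=\sum_p(\frac23)^p|\mathcal L_p|$.

The function $e_p$ is $p$-Lipschitz and has total variation $2$. By (G2) and (G3), the sub-Gaussian norm of $\mathcal L_p$ is $O(p)$. That of $\mathcal L$ is therefore $O(1)$, and so $e^{\varepsilon\mathcal L^2}-1$ has mean $O(\varepsilon)$.
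\end{proof}

\section{Asymptotic behavior of the functions $G_m$}

We write
\[
q=e^{-s},\qquad s=\beta(1+i\xi),\qquad|\beta\xi|\leq\pi,\qquad Q:=\frac1{\lambda\beta^2}.
\]
In this section $o(1)$ refers to $\beta\to0$ and is uniform in all other variables, including $N$ and $m$. We begin by shrinking the $w$-contours in \eqref{Gm}.

Let $0\leq k\leq m$ and $\ell\in\{1,\dots,R\}^{m-k}$. Define $T_{\ell,k}(q)$ by the integral in \eqref{Gm}, without the factor $m!^{-2}$, and with two changes. For $a\leq m-k$, we replace the integral over $w_a$ by the residue at $w_a=x^{\ell_a}z_a$. For $a>m-k$, we integrate over $|w_a|=|q|^{R+1/2}$.

We will also let the variables $z_a$ with $\ell_a=1$ leave the unit circle, subject to
\begin{equation}\label{strip}
\big|\log|z_a|\big|\leq\frac\beta4.
\end{equation}

\begin{lemma}\label{decomp}
The functions $T_{\ell,k}$ are holomorphic for $0<|q|<1$, and
\begin{equation}\label{GT}
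G_m=\sum_{k=0}^m\frac1{(m-k)!\,k!^2}\sum_{\ell\in\{1,\dots,R\}^{m-k}}T_{\ell,k}.
\end{equation}
After the residues are taken, each of the $m(m+1)/2$ factors in \eqref{J} is holomorphic in the range \eqref{strip} and has modulus at most $e^{O(1/\beta)}$.
\end{lemma}

\begin{proof}
Fix distinct $z_1,\dots,z_m$ on the unit circle, and move $w_1,\dots,w_m$ one at a time to the circle of radius $|q|^{R+1/2}$. Since $\omega_j=O_q(|q|^{jL})$, the exponential in \eqref{Gm} stays holomorphic. The only poles met by $w_a$ are simple ones at $x^hz_b$ with $1\leq h\leq R$.

Once such a residue is taken, the numerator of $J$ vanishes whenever another $w$-variable lies in $x^\Z z_b$. So each $z_b$ is used at most once. There are $\binom mk^2(m-k)!$ ways to match $m-k$ of the $w_a$ with distinct $z_b$, and \eqref{GT} follows by symmetry.

Let $|u|=|q|^t$ with $|t|\leq R+1$. The product defining $\Phi$ shows that $\log|\Phi(u)|\leq O(1/\beta)$. It also gives $\log|\Phi(u)|\geq-O(1/\beta)$ if $t$ has distance at least $\frac14$ from $\Z$. This bounds the factors of $J$ with one index, because a residue at $x^h$ is a difference of integrals over the circles $t=h\pm\frac12$.

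With $y_a=w_a/z_a$ and $u=z_a/z_b$, a factor with two indices is
\[
\frac{\Phi(u)\Phi(uy_a/y_b)}{\Phi(uy_a)\Phi(u/y_b)}.
\]
Consider it on the annulus $|\log|u||\leq\beta/2$ if $a,b\leq m-k$, and on $|\log|u||\leq\beta/4$ otherwise. There the denominator can vanish only at $u=1$, to order at most two, and $\Phi(u)$ cancels this zero. The bounds above apply on the boundary circles, so the maximum principle gives the claimed estimate.

Finally, $T_{\ell,k}$ is holomorphic because its contours can be kept fixed under small changes of $q$.
\end{proof}

Next we treat the exponential in \eqref{Gm}. Put
\[
\gamma_j:=-\omega_j\left(1-x^j\right)\left(1-x^{-j}\right),\qquad\Gamma(u):=\sum_{j\geq1}\frac{\gamma_j}{2j}\left(u^j+u^{-j}\right).
\]
Define $\xi_j$ by $q^j=e^{-j\beta(1+i\xi_j)}$ with $|j\beta\xi_j|\leq\pi$, so that $\xi_1=\xi$.

\begin{lemma}\label{omegaLemma}
We have
\[
\sum_{j\geq1}\frac{|\omega_j|}je^{j\beta(R+1)}\leq(C_\alpha+o(1))Q.
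\]
If $|\log|u||\leq(R+1)\beta$ and $v=\arg u$, then
\[
\Gamma(u)=Q\Bigg(\sum_{j\geq1}\frac{(\alpha^{-j}-1)\cos jv}{j^3(1+i\xi_j)^2}+o(1)\Bigg).
\]
For $\xi\in I$ this equals $Q(\psi(v)(1+i\xi)^{-2}+o(1))$.
\end{lemma}

\begin{proof}
Since $x_1x_2/x_3=\alpha$, the largest of the three numbers $|1-x_a^j|$ is $\gg|1-\alpha^j|\gg1/j$. Each of them is at least $1-e^{-j\beta}$. From $|\omega_j|\leq3e^{-jL\beta}/\prod_a|1-x_a^j|$ we obtain
\[
|\omega_j|e^{j\beta(R+1)}\ll\frac Qj,\qquad|\gamma_j|e^{j\beta(R+1)}\ll\frac Q{j^2}.
\]
It therefore suffices to show, for each fixed $j$, that
\[
\frac{\omega_j}Q=\frac1{j^2(1-\alpha^j)(1+i\xi_j)^2}+o(1),\qquad\frac{\gamma_j}Q=\frac{\alpha^{-j}-1}{j^2(1+i\xi_j)^2}+o(1).
\]
By compactness we may assume that $q^j$ tends to a limit $q_*$. If $q_*=1$, both formulas follow from Taylor's theorem.

If $q_*\neq1$, then $|\xi_j|\to\infty$. Moreover, at most one of $\alpha^jq_*$, $q_*^L$, $q_*^{L+1}$ equals $1$, because $\alpha$ is not a root of unity. So $\omega_j$ and $\gamma_j$ are $O(1/\beta)$, and the formulas hold again.

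For the last statement, note that if $\xi\in I$, then $\xi_j=\xi$ for fixed $j$ and small $\beta$.
\end{proof}

Consider a term $T_{\ell,k}$. We call the points $x^hz_a$, with $a\leq m-k$ and $0\leq h<\ell_a$, its \emph{links}, and list them as $u_1,\dots,u_M$. Thus $M=\sum_a\ell_a$. The \emph{weight} of the term is
\[
\mu:=M+Rk.
\]
There are at most $(\mu+1)2^\mu$ terms of weight $\mu$, and they all have $m\leq\mu$.

The indices $a\leq m-k$ contribute $(1-x^j)\sum_bu_b^j$ to $P_j$. Consequently
\begin{equation}\label{links}
-\sum_{j\geq1}\frac{\omega_j}jP_jP_{-j}=\sum_{a,b=1}^M\Gamma\left(\frac{u_a}{u_b}\right)+\mathcal E.
\end{equation}
The terms of $P_jP_{-j}$ that involve an index $a>m-k$ have total modulus at most $(8Mk+4k^2)e^{j\beta(R+1)}$, throughout the range \eqref{strip}. By Lemma \ref{omegaLemma}, $|\mathcal E|\leq9C_\alpha Qk\mu$ for small $\beta$. On the other hand, $\Theta(\xi)(\mu^2-M^2)\geq\frac15Rk\mu\geq20C_\alpha k\mu$. Hence
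\begin{equation}\label{Ebound}
|\mathcal E|\leq Q\left(\Theta(\xi)\left(\mu^2-M^2\right)-C_\alpha k\mu\right).
\end{equation}

\subsection{Bounds near the dominant pole}
In this subsection $|\xi-\xi_0|\leq\frac1{20}$. Then $\xi\in I$, and $Q\Theta(\xi)$ is the real part of $A/(\lambda s^2)$.

The main terms are those with $k=0$ and all $\ell_a=1$. Write $z_a=e^{iv_a}$. A direct calculation shows that an index with $\ell_a=1$ contributes $x^NB$ to the integrand, and that a pair of such indices contributes $V(v_a-v_b)$. Here
\[
B:=\frac{e^{\Gamma(1)}}{1-x^{-1}},\qquad V(v):=\frac{(1-e^{iv})(1-e^{-iv})}{(1-x^{-1}e^{iv})(1-x^{-1}e^{-iv})}e^{2\Gamma(e^{iv})}.
\]
The function $V$ is even and holomorphic for $|\im v|<\beta$. Define $\kappa=\kappa(s)$, with $\re\kappa>0$, by the Taylor expansion
\[
V(v)=B^2v^2\left(1-\frac{v^2}{2\kappa^2}+\cdots\right),
\]
and put $\widetilde V(r):=(\kappa B)^{-2}V(\kappa r)$.

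\begin{lemma}\label{VLemma}
We have $\kappa^{-2}\sim-2\lambda^{-1}s^{-2}\log(1/\beta)$. In particular, $\kappa=o(\beta)$, and $|\arg\kappa|<\frac\pi5$ for small $\beta$. Moreover:
\begin{enumerate}
\item On any fixed disc about $0$ we have $\widetilde V(r)=r^2e^{-r^2/2+W(r)}$, where $W$ is even and holomorphic, $W(0)=0$, and $W=o(1)$.
\item For fixed $t$ we have $\widetilde V(r)=r^2e^{-r^2/2}+o(1)$, uniformly for $|\re(\kappa r)|\leq\pi$ and $|\im(\kappa r)|\leq t|\kappa|$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the present range of $s$,
\begin{equation}\label{gammaj}
\gamma_j=\frac{\alpha^{-j}-1}{\lambda j^2s^2}+O\left(\frac1{j\beta}\right)\quad(j\beta\leq1),\qquad\gamma_j\ll e^{-(L-1)j\beta}\quad(j\beta>1).
\end{equation}
The partial sums of $\sum_j\alpha^{-j}/j$ are bounded. Hence
\[
\frac1{2\kappa^2}=\sum_{j\geq1}j\gamma_j+O(1)=-\frac{\log(1/\beta)}{\lambda s^2}+O\left(\beta^{-2}\right).
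\]
The bound for $\arg\kappa$ follows, since $|\arg s-\frac\pi3|<0.03$.

For $v=\kappa r$ with $|v|\leq2\beta$, Taylor's theorem and \eqref{gammaj} give
\[
W(r)\ll\left|\frac v\beta\right|^4\ll\frac{|r|^2}{\log(1/\beta)}.
\]
This proves (1). It also proves (2) for $|\re v|\leq\beta$, because $\re r^2\geq\frac14|r|^2-O(t^2)$ in the strip.

Now let $y:=|\re v|\geq\beta$ and $U:=(y/\beta)^2\log(2\pi/y)$. Then $U\gg(y/\beta)\log(1/\beta)$. In the sum $\Gamma(1)-\Gamma(e^{iv})=\sum_j\gamma_j(1-\cos jv)/j$, we first replace $v$ by $y$ and then replace each $\gamma_j$ by $(\alpha^{-j}-1)/(\lambda j^2s^2)$. By \eqref{gammaj},
\[
\Gamma(1)-\Gamma\left(e^{iv}\right)=\frac{A-\psi(y)}{\lambda s^2}+O\left(\frac{t|\kappa|y}{\beta^2}\log\frac{2\pi}y+\frac y\beta\right).
\]
The error is $o(U)$, and the main term has real part $\gg U$ by Lemma \ref{psiLemma}(1).

The remaining factor of $\widetilde V$ is $O(y^2|\kappa|^{-2})$ for $y\leq1$ and $O(\beta^{-2}|\kappa|^{-2})$ for $y\geq1$. In both cases it is $O(U^3)$. So $\widetilde V(r)\to0$. Also $r^2e^{-r^2/2}\to0$, since $|r|\geq\beta/|\kappa|\to\infty$.
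\end{proof}

Call a function $Y(v_1,\dots,v_m)$ \emph{admissible} if it is $2\pi$-periodic in each variable, holomorphic for $|\im v_a|\leq\beta/4$, and invariant under simultaneous real translations. Let $\|Y\|$ be its supremum on this region, and set
\[
\langle Y\rangle_m:=\frac{B^m}{(2\pi)^mm!}\int_{[-\pi,\pi]^m}Y(v)\prod_{a<b}V(v_a-v_b)\,dv.
\]
The next proposition evaluates $\langle1\rangle_m$. It also shows that inserting $Y$ does not undo the cancellation in the integral.

\begin{proposition}\label{gas}
There are a holomorphic function $F(s)=A/(\lambda s^2)+o(Q)$ and positive numbers $K_m$ with $K_{m+1}\asymp K_m$ such that the following holds. Put $Z_m:=K_m\kappa^{-1}e^{m^2F(s)}$. If $m\geq\frac1{100}\log(1/\beta)$ and $Y$ is admissible, then
\[
\langle1\rangle_m=Z_m(1+o(1)),\qquad\langle Y\rangle_m\ll|Z_m|\,\|Y\|.
\]
\end{proposition}

\begin{proof}
Let $\rho$ be a large absolute constant. In this proof $C$ and $c$ denote positive constants independent of $\rho$, and $\beta$ is small in terms of $\rho$. Assume that $\|Y\|=1$. Substituting $v_a=\kappa r_a$ gives
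\begin{equation}\label{scaled}
\langle Y\rangle_m=\frac{(\kappa B)^{m^2}}{(2\pi)^mm!}\,\mathcal J,\qquad\mathcal J:=\int Y\prod_{a<b}\widetilde V(r_a-r_b)\,dr.
\end{equation}
Each $r_a$ runs over a segment of the line $\kappa^{-1}\R$. By the hypothesis on $m$, this segment has length at most $e^{Cm}$. On the line we have $\re r^2\geq\frac14|r|^2$ and $|\widetilde V|\leq C$.

\smallskip
\emph{Step 1: removing the translation invariance.}
Put $\delta:=\rho^2|\kappa|$ and $\varepsilon:=10^{-3}$. Let $\chi$ be the continuous $2\pi$-periodic function which equals $v$ on $[-\delta,\delta]$ and is linear on $[\delta,2\pi-\delta]$. Call $v_a$ \emph{near} if it lies in $[-\delta,\delta]$ modulo $2\pi$, and \emph{far} otherwise. Let $\mathcal D$ be the set of $v$ with at most $\varepsilon m$ far coordinates. Define
\[
\Sigma(v):=\frac1\kappa\sum_a\chi(v_a),\qquad p(v):=\frac{\mathbf 1_{\mathcal D}(v)}{\kappa\sqrt{2\pi}}e^{-\Sigma(v)^2/2}\sum_a\chi'(v_a).
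\]
Write $v+t$ for the translate of all coordinates by $t$. Over one period, $t\mapsto\Sigma(v+t)$ has total variation at most $4m\rho^2$. Hence $\int_{-\pi}^\pi|p(v+t)|\,dt\leq4m\rho^2$.

Say that $v$ is \emph{clustered} if an arc of length $\delta/50$ contains at least $(1-\varepsilon)m$ of its coordinates. Suppose this holds, and center the arc at $0$. Then $v+t\in\mathcal D$ for $|t|\leq0.99\delta$, and $v+t\notin\mathcal D$ for $1.01\delta<|t|\leq\pi$. For $0.99\delta\leq|t|\leq1.01\delta$, the sum $\sum_a\chi(v_a+t)$ has the sign of $t$ and modulus at least $m\delta/2$. Taking $\Sigma$ as the variable of integration, we find
\[
\int_{-\pi}^\pi p(v+t)\,dt=1+O\left(m\rho^2e^{-c\rho^4m^2}\right).
\]

If $v$ is not clustered, then every coordinate has distance more than $\delta/100$ from at least $\varepsilon m$ others. Lemma \ref{VLemma}(2) then gives $\prod|\widetilde V|\leq e^{(C-c\rho^4)m^2}$. The integrand of $\mathcal J$ is translation invariant, so
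\begin{equation}\label{gauge}
\mathcal J=2\pi\int p\,Y\prod_{a<b}\widetilde V(r_a-r_b)\,dr+O\left(e^{(C-c\rho^4)m^2}\right).
\end{equation}

\smallskip
\emph{Step 2: a change of variables.}
Let $\varphi$ be holomorphic and bounded by $1$ on $|y|<2\rho$. Put $r(y):=y+\varphi(y)$ and
\[
\mathcal N_\varphi(y):=\int\left(\log\frac{r(y)-r(y')}{y-y'}+\frac12W\big(r(y)-r(y')\big)\right)d\sigma(y')-\frac{\varphi(y)^2}4.
\]
For $y'\in[-2,2]$, the maximum principle bounds the difference quotient of $\varphi$ by $\sup|\varphi|/(\rho-1)$. So $\varphi\mapsto\mathcal N_\varphi$ is $C$-Lipschitz in the supremum norm, and $\mathcal N_0=o(1)$. The map
\[
\varphi\longmapsto\frac{2\left(\mathcal N_\varphi(y)-\mathcal N_\varphi(0)\right)}y
\]
thus has Lipschitz constant at most $C/\rho$. It is a contraction of the unit ball. Its fixed point satisfies $\varphi=o(1)$ and depends holomorphically on $s$.

For this $\varphi$ define
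\begin{multline*}
\mathcal K(y,y'):=\log\frac{r(y)-r(y')}{y-y'}+\frac12W\big(r(y)-r(y')\big)\\
-\frac14\left(r(y)^2-y^2+r(y')^2-y'^2\right).
\end{multline*}
Then $\mathcal K=o(1)$ for $|y|,|y'|\leq\frac32\rho$. The fixed point equation says that $\int\mathcal K(y,y')\,d\sigma(y')$ does not depend on $y$. Call its value $F_*=F_*(s)$. For $n\geq0$ set
\[
\Pi_n(r):=e^{-\frac n2\sum_{a\leq n}r_a^2}\prod_{a<b\leq n}(r_a-r_b)^2e^{W(r_a-r_b)}.
\]
Under $r_a=r(y_a)$, the form $\Pi_n\,dr$ becomes $\exp(\sum_{a,b}\mathcal K(y_a,y_b))\varrho_n(y)\,dy$, with the diagonal terms supplying the Jacobian. Let $\mathcal C:=r([-\rho,\rho])$. Lemma \ref{GUE}, applied to $\mathcal K-F_*$, and (G1) yield
\begin{equation}\label{core}
\int_{\mathcal C^n}|\Pi_n|\,|dr|\leq2g_n\big|e^{n^2F_*}\big|,\qquad\int_{\mathcal C^m}\Pi_m\,dr=g_me^{m^2F_*}(1+o(1)).
\end{equation}
Since $g_m\geq e^{-Cm^2}$, the error in \eqref{gauge} is $o(g_m|e^{m^2F_*}|)$.

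\smallskip
\emph{Step 3: deforming the contour.}
In \eqref{gauge}, fix the set of far variables and their values. Let their number be $k_1\leq\varepsilon m$. The integrand extends holomorphically to $|r_a|\leq\rho^2$ in each near variable. We deform each near segment, keeping its endpoints, into $\mathcal C$ together with two straight \emph{sides}.

On the sides we have $|r|\geq\rho/2$ and $\re r^2\geq\frac14|r|^2$. On $\mathcal C$ we have $|r|\leq2\rho$ and $\re r^2\geq-1$. Suppose that $n$ variables lie on $\mathcal C$ and $k_2$ lie on the sides, so that $k_1+k_2=m-n$.

Let $\Sigma_1$ be the contribution of the far variables to $\Sigma$. Then $|\Sigma_1|\leq k_1\rho^2$ and $\re\Sigma_1^2\geq0$. With sums running over the near variables,
\[
\sum_{a<b}(r_a-r_b)^2+\Sigma^2=(m-k_1)\sum_ar_a^2+2\Sigma_1\sum_ar_a+\Sigma_1^2.
\]

We first bound the pairs consisting of a far variable $r'$ and a near variable $r$. Choose $r'$ modulo its period so that $|\re(\kappa(r'-r))|\leq\pi$. Then $|r'|\geq\rho^2$ and $\re(r'-r)^2\geq\frac18|r'|^2-9|r|^2$. Lemma \ref{VLemma}(2) gives
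\[
\big|\widetilde V(r'-r)\big|e^{\rho^2|r|}\leq\exp\left(-\frac{\rho^4}{40}+15|r|^2\right).
\]
The factor $e^{\rho^2|r|}$ accounts for the cross term with $\Sigma_1$. For $r\in\mathcal C$ the right side is at most $e^{-\rho^4/50}$.

Next let $r$ lie on a side. We assign to it three quantities: its Gaussian factor, the factors $e^{15|r|^2}$ just obtained, and the factors $(r-r_b)^2e^{W(r-r_b)}$ in which $r_b$ lies on $\mathcal C$ or is a side variable of smaller modulus. Their product has modulus at most
\[
\left(C|r|^2\right)^m\exp\left(-\frac{(1-\varepsilon)m}8|r|^2+15\varepsilon m|r|^2\right)\leq e^{-m\rho^2/40}.
\]

The pairs of far variables contribute at most $e^{Cmk_1}$. Replacing $m-k_1$ by $n$ in the Gaussian factors on $\mathcal C$ costs at most $e^{mk_2}$. Since $|\sum_a\chi'(v_a)|\leq m$, the integrand in \eqref{gauge} is bounded by
\[
\frac m{|\kappa|}e^{(C-c\rho^2)m(m-n)}|\Pi_n|.
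\]

The choice of the $m-n$ variables off $\mathcal C$, and the lengths of their paths, contribute at most $e^{Cm(m-n)}$. By \eqref{gratio}, we also have $g_n|e^{n^2F_*}|\leq e^{Cm(m-n)}g_m|e^{m^2F_*}|$. For large $\rho$, the terms with $n<m$ therefore sum to $O(e^{-m}m|\kappa|^{-1}g_m|e^{m^2F_*}|)$.

The term with $n=m$ equals $\sqrt{2\pi}\,m\kappa^{-1}\int_{\mathcal C^m}Y\Pi_m\,dr$. By \eqref{scaled} and \eqref{core}, both claims hold with
\[
F:=\log(\kappa B)+F_*-\frac34,\qquad K_m:=\frac{\sqrt{2\pi}\,g_me^{3m^2/4}}{(2\pi)^m(m-1)!}.
\]
Here $\log B=\Gamma(1)-\log(1-x^{-1})$. Lemma \ref{omegaLemma} gives the stated form of $F$, and \eqref{gratio} gives $K_{m+1}\asymp K_m$.
\end{proof}

Let $H_\mu(q)$ be the sum of all terms of weight $\mu$ in \eqref{GT}, over all $m$ and with their coefficients.

\begin{proposition}\label{near}
If $|\xi-\xi_0|\leq\frac1{20}$ and $\mu\geq\frac1{50}\log(1/\beta)$, then
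\[
H_\mu(q)=x^{\mu N}Z_\mu\,(1+o(1)).
\]
\end{proposition}

\begin{proof}
The term with $k=0$ and $\ell=(1,\dots,1)$ is $x^{\mu N}\langle1\rangle_\mu$. Take any other term, and let $n<\mu$ be the number of indices with $\ell_a=1$. Integrating over the variables of all other indices, we may write
\[
T_{\ell,k}=x^{\mu N}n!\,\langle Y\rangle_n.
\]
By Lemma \ref{decomp}, the function $Y$ is admissible. We estimate the factors that make up its integrand.

The factors $(x^{-R}w_a/z_a)^N$ with $a>m-k$ have modulus at most $1$. There are $O((\mu-n)\mu)$ factors from $J$, each of modulus at most $e^{o(Q)}$. From \eqref{links} there remain $\mathcal E$ and $M^2-n^2$ terms $\Gamma(u_a/u_b)$. By Lemmas \ref{omegaLemma} and \ref{psiLemma}(1), each of these terms has real part at most $Q(\Theta(\xi)+o(1))$. If $|\arg(u_a/u_b)|\geq1$, this bound improves by a fixed positive multiple of $Q$.

The indices with $\ell_a\geq2$ have $M-n$ links in total. Among these there are at least $(M-n)/3$ disjoint pairs of the form $u,xu$. As $\theta>3$, every link has angular distance at least $1$ from one member of each pair. So the improvement occurs at least $(M-n)M/3$ times. Moreover,
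\[
(\mu-n)\mu\leq(M-n)M+2Rk\mu.
\]
Together with \eqref{Ebound}, this gives a constant $c>0$ such that
\[
\log\|Y\|\leq Q\left(\Theta(\xi)\left(\mu^2-n^2\right)-2c(\mu-n)\mu\right).
\]

If $n\geq\mu/2$, we apply Proposition \ref{gas} and note that
\[
\log|Z_n/Z_\mu|=-\left(\mu^2-n^2\right)Q(\Theta(\xi)+o(1)).
\]
If $n<\mu/2$, we use the trivial bound $|\langle Y\rangle_n|\leq|B|^{n^2}\|Y\|$. In both cases $\langle Y\rangle_n\ll|Z_\mu|e^{-cQ\mu}$. Since $n\leq m-k$ and there are at most $(\mu+1)2^\mu$ terms, the proposition follows.
\end{proof}

\subsection{Bounds away from the dominant pole}
On the rest of the circle, absolute values suffice.

\begin{proposition}\label{far}
For every term of weight $\mu$ and every $\xi$,
\[
|T_{\ell,k}(q)|\leq\exp\left(-\mu N\beta+\mu^2Q\left(\Theta(\xi)+o(1)\right)\right).
\]
\end{proposition}

\begin{proof}
We have $\prod_a|w_a/z_a|^N\leq e^{-\mu N\beta}$, and Lemma \ref{decomp} gives $|J|\leq e^{o(\mu^2Q)}$. In view of \eqref{links} and \eqref{Ebound}, it remains to show that
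\[
\re\sum_{a,b=1}^M\Gamma\left(\frac{u_a}{u_b}\right)\leq M^2Q\left(\Theta(\xi)+o(1)\right).
\]
We may assume that $M\geq1$, and we apply Lemma \ref{omegaLemma}. For $\xi\in I$ the bound then follows from Lemma \ref{psiLemma}(1). For $\xi\notin I$ it follows from Lemma \ref{psiLemma}(2) with $t_j=M^{-2}|\sum_ae^{ij\arg u_a}|^2$.
\end{proof}

\section{The Circle Method}

We now apply Wright's form of the Circle Method \cite{Wr}, keeping the estimates uniform in a second parameter as in \cite{BD}. In our case that parameter is the weight $\mu$. Write $[q^E]$ for a Laurent coefficient in $0<|q|<1$. By \eqref{valuation} and \eqref{GT},
\begin{equation}\label{tausum}
\tau_N(E)=\sum_{m\leq E/N}\sum_{k,\ell}\frac{[q^E]T_{\ell,k}}{(m-k)!\,k!^2}.
\end{equation}
All terms here have weight at most $RE/N$, and every term of weight at most $E/N$ occurs.

Let $m_0\geq\frac15\log N$ be a positive integer. In this section $o(1)$ refers to $m_0/N\to0$. Put
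\[
\beta_0:=\left(\frac{2\Theta_0m_0}{\lambda N}\right)^{\frac13},\qquad S_0:=\frac{\Theta_0m_0^2}{\lambda\beta_0^2}=\frac{m_0N\beta_0}2.
\]
Then $\beta_0\to0$ and $S_0/m_0^2\to\infty$. We will see that, for a suitable $E$ close to $2m_0N$, the single weight $\mu=m_0$ dominates \eqref{tausum}. This rules out cancellation between different weights.

\subsection{Approximating the main term}

\begin{proposition}\label{mainterm}
Fix a sufficiently small $\eta>0$. There is an integer $E=(2+o(1))m_0N$ such that
\[
\log\Bigg|\sum_{|\mu-m_0|\leq\eta m_0}[q^E]H_\mu\Bigg|=(3+o(1))S_0.
\]
\end{proposition}

The proof rests on the saddle points of
\[
f(s):=(E-\mu N)s+\mu^2F(s).
\]
Write $\mu=\nu m_0$, $E=tm_0N$, and $s=\beta_0z$. Let $z_0:=1+i\xi_0$, so that $z_0^3=A/\Theta_0$. Uniformly in a small fixed disc about $z_0$,
\begin{equation}\label{phase}
\frac{f(\beta_0z)}{S_0}=2(t-\nu)z+\nu^2\left(\frac{z_0^3}{z^2}+o(1)\right).
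\end{equation}
The limit has a simple critical point at $z_0(\nu^2/(t-\nu))^{1/3}$.

For $(\nu,t)$ in a small complex neighborhood of $(1,2)$, Rouch\'e's theorem gives a unique nearby critical point $s_\mu$ of $f$. It depends holomorphically on $(\nu,t)$. Hence, for real $|\nu-1|\leq\eta$ and $|t-2|\leq\eta$,
\begin{equation}\label{Smu}
S(\mu):=\re f(s_\mu)=S_0\left(3\big(\nu(t-\nu)\big)^{\frac23}+o(1)\right).
\end{equation}
By Cauchy's estimates, \eqref{Smu} may be differentiated in $\nu$ and $t$.

\begin{lemma}\label{saddle}
For integers $\mu$ and $E$ in this range,
\[
\big|[q^E]H_\mu\big|\asymp\sqrt{\frac{\log(1/\beta_0)}{S_0}}\,K_\mu e^{S(\mu)}.
\]
\end{lemma}

\begin{proof}
With $\beta:=\re s_\mu$, Cauchy's formula reads
\[
[q^E]H_\mu=\frac1{2\pi i}\int_{\beta-i\pi}^{\beta+i\pi}H_\mu\left(e^{-s}\right)e^{Es}\,ds.
\]
Note that $\im s_\mu/\beta\to\xi_0$. Also $\log(1/\beta)\leq\frac13\log N+O(1)$, so Proposition \ref{near} applies on the arc $|\xi-\xi_0|\leq\eta$. There the integrand is
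\[
\alpha^{\mu N}K_\mu\kappa(s)^{-1}e^{f(s)}(1+o(1)).
\]

On this arc the second $z$-derivative of \eqref{phase} is close to $6/z_0$, which has positive real part. So $\re f$ decreases quadratically away from $s_\mu$, and Laplace's method applies with large parameter $S_0$. The integral of the absolute value has the same order as the resulting Gaussian integral, so the factor $1+o(1)$ is harmless. By Lemma \ref{VLemma}, we have $\kappa(s)/\kappa(s_\mu)\sim s/s_\mu$ and $\beta_0/|\kappa|\asymp\sqrt{\log(1/\beta_0)}$. The arc therefore contributes the claimed order of magnitude.

For $|\xi-\xi_0|\geq\eta$ we use Proposition \ref{far} and \eqref{gap}. Since
\[
S(\mu)=(E-\mu N)\beta+\mu^2Q(\Theta_0+o(1)),
\]
this part is $O(e^{S(\mu)-cS_0})$ for some $c>0$. It is negligible, because $K_\mu=e^{O(m_0)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainterm}]
By \eqref{Smu},
\[
S'(m_0)=\frac{S_0}{m_0}\left(\frac{2(t-2)}{(t-1)^{1/3}}+o(1)\right).
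\]
This vanishes at some $t=2+o(1)$. Changing $E$ by at most $1$ changes it by $O(S_0/(m_0^2N))=o(1)$. We may thus choose an integer $E=(2+o(1))m_0N$ with $|S'(m_0)|\leq1$.

Again by \eqref{Smu}, we have $S''(\mu)\leq-2S_0/m_0^2$ for $|\mu-m_0|\leq\eta m_0$. Since $K_{\mu+1}\asymp K_\mu$, Lemma \ref{saddle} gives
\[
\frac{[q^E]H_\mu}{[q^E]H_{m_0}}\ll\exp\left(O(|\mu-m_0|)-\frac{S_0}{m_0^2}(\mu-m_0)^2\right).
\]
As $S_0/m_0^2\to\infty$, these ratios sum to $o(1)$ over $\mu\neq m_0$. Finally, Lemma \ref{saddle} and \eqref{Smu} show that $\log|[q^E]H_{m_0}|=(3+o(1))S_0$.
\end{proof}

\subsection{The remaining terms}

\begin{proposition}\label{errorterm}
Let $E\leq(2+o(1))m_0N$. Every term of weight $\mu=\nu m_0$ in \eqref{tausum} satisfies
\[
\log\big|[q^E]T_{\ell,k}\big|\leq S_0\left(3-2\min\left\{(1-\nu)^2,\tfrac14\right\}+o(1)\right).
\]
\end{proposition}

\begin{proof}
We have $\nu\leq3R$. Use Cauchy's inequality and Proposition \ref{far} with $\beta=b\beta_0$, where $b:=\max\{\nu,\frac12\}$. The left side is then at most
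\[
S_0\left(2(2-\nu)b+\frac{\nu^2}{b^2}+o(1)\right).
\]
For $\nu\geq\frac12$, the main term in parentheses is $3-2(1-\nu)^2$. For $\nu\leq\frac12$, it is $2-\nu+4\nu^2\leq\frac52$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{twisted}]
For $E'=O(m_0N)$, the sum \eqref{tausum} for $\tau_N(E')$ has $e^{O(m_0)}=e^{o(S_0)}$ terms. Also,
\[
3S_0=\frac34\left(\frac{\Theta_0}\lambda\right)^{\frac13}(2m_0N)^{\frac43}N^{-\frac23},\qquad\Theta_0^{\frac13}=\re\left(A^{\frac13}\right).
\]
The upper bound follows by applying Proposition \ref{errorterm} to every $E'\leq E$, with $m_0=\lceil E/(2N)\rceil$.

For the lower bound, fix $0<\varepsilon<\frac12$ and take $m_0=\lfloor(1-\varepsilon)E/(2N)\rfloor$. Proposition \ref{mainterm} provides an $E'\leq E$ for which the weights $|\mu-m_0|\leq\eta m_0$ contribute $e^{(3+o(1))S_0}$ in absolute value. By Proposition \ref{errorterm}, the other weights contribute at most $e^{(3-2\eta^2+o(1))S_0}$. Hence $\log|\tau_N(E')|=(3+o(1))S_0$. Letting $\varepsilon\to0$ completes the proof.
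\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Euler's pentagonal number theorem, the coefficients of $1/\mathcal I_\infty$ lie in $\{0,\pm1\}$. A monomial contributing to $q^{E'}$ in \eqref{taudef} has total degree at most $E'$. Therefore
\[
\max_{E'\leq n}|\tau_N(E')|\leq(n+1)^6D_N(n).
\]
Theorem \ref{twisted} now gives \eqref{mainbound} for $N\log N\leq n\leq\delta N^2$, where $\delta>0$ is a small constant. Since $D_N$ is nondecreasing, the bound extends to $n\leq N^2$ with a smaller $c$.

Commutators involve only the traceless parts of the $X_a$. So $\mathcal A_N^{\mathrm{GL}_N}$ is the tensor product of $\C[\tr X_1,\tr X_2,\tr X_3]$ with a subcomplex, and $h_N(\bn)$ is nondecreasing in each $n_a$. As $h_N\geq|d_N|$, we obtain
\[
h_N(\bn)\geq D_N\left(\min\{n_1,n_2,n_3\}\right).
\]
With \eqref{mainbound}, this is the lower bound in Conjecture \ref{conj}.

For the upper bounds, note that $\mathcal A_N$ has $7N^2$ generators. It therefore contains at most $2^{n+7N^2}$ monomials of total degree at most $n$.
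\end{proof}

\begin{proof}[Proof of Corollary \ref{fortuitous}]
The reduced cyclic homology of the polynomial ring is a quotient of the space of polynomial differential forms on $\C^3$. So it has dimension $O(j^2)$ in total degree $j$. The gravitons of total degree $n$ thus have dimension at most
\[
[q^n]\prod_{j\geq1}\left(1-q^j\right)^{-O(j^2)}=e^{O(n^{3/4})}.
\]
By the monotonicity of $h_N$, the space $\mathcal H_N$ has dimension at least $D_N(n)$ in total degree $n$. For $n\geq CN^{8/7}$ we have $n^{4/3}N^{-2/3}\geq C^{7/12}n^{3/4}$. The claim now follows from \eqref{mainbound} if $C$ is large.
\end{proof}

\end{document}
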